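\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\mathbf n}
\newcommand{\V}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Parabolic $\mathcal W$-algebras and their cyclic analogues]
{Parabolic $\mathcal W$-algebras and their cyclic analogues: rationality and Haagerup--Izumi modular data}
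\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study vertex operator algebras $\V(\n)$ indexed by cyclic sequences of integers $\n=(n_1,\dots,n_l)$. They are infinite sums of degenerate modules for $l$ Virasoro algebras with irrational parameters. For $l=1$ they are the parabolic algebras $\mathcal W(2,8k)$ at $c=1-24k$, whose rationality was predicted in the early 1990s. First we prove that every $\V(\n)$ is $C_2$--cofinite, by adapting an argument of Adamovi\'c, Lin and Milas. Then we prove rationality, classify the irreducible modules, and compute their characters and the $S$--matrix. Finally, for every odd $\nu$ we obtain a strongly rational vertex operator algebra of central charge $-5\nu$ which realizes, up to a pointed factor and Galois conjugation, the Haagerup--Izumi modular data of Evans and Gannon.
\end{abstract}

\tableofcontents

\section{Introduction}

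The $\mathcal W$--algebras of type $(2,8k)$ and central charge $c=1-24k$, where $4k$ is a positive integer, were first met in computer searches for algebras with two generators \cite{BFK}, \cite{EFH}. Flohr \cite{Fl} described the whole \emph{parabolic} series by means of screened vertex operators. He proposed its characters and $S$--matrix, and argued at a physical level of rigor that all of its members are rational. Characters of the same kind reappeared in work of Gang, Kim and Lee on three-dimensional $S$--fold theories \cite{GK}, \cite{GKL}. They predict non-unitary rational conformal field theories whose modular data generalize the Haagerup--Izumi data of Evans and Gannon \cite{EG}. The problem of realizing these data by vertex operator algebras was raised in \cite{EG}. The Haagerup case at central charge eight is the subject of the recent preprint \cite{Ar}.

To our knowledge, neither $C_2$--cofiniteness nor rationality has been proved for the parabolic series, apart from small members which can be identified with familiar algebras. Theorems on extensions and orbifolds, including the recent solution of the finite orbifold problem \cite{Ri}, do not reach it, since there is no known $C_2$--cofinite algebra from which to start.

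We take our starting point from the work of Adamovi\'c, Lin and Milas \cite{ALM} on the dihedral orbifolds of the triplet algebra, which are also infinite sums of degenerate Virasoro modules. They first remove all but finitely many primary vectors from the $C_2$--algebra. Then they evaluate the product $Y(u,z)u$ of one primary vector on a character of the $C_2$--algebra of a subalgebra. The result grows exponentially, so its Taylor coefficients cannot all vanish, although they come from vectors in $C_2$. In our situation a hypergeometric function replaces their exponential, and its \emph{rate} of growth gives the relation we need. The argument works for a much larger family.

Let $\n=(n_1,\dots,n_l)$ be integers with $n_i\ge2$, not all equal to $2$. Indices are read modulo $l$. There are irrational numbers $t_i>1$ with
\begin{equation}\label{cycle}
t_i+t_{i-1}^{-1}=n_i .
\end{equation}
Let $L^t_{r,s}$ be the degenerate irreducible Virasoro module of central charge $13-6t-6t^{-1}$. A standard gluing construction (cf. \cite{BFL}, \cite{FG}, \cite{CKM}) makes
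$$
\V(\n)=\bigoplus_{r_1,\dots,r_l\ {\rm odd}} L^{t_1}_{r_1,r_2}\otimes L^{t_2}_{r_2,r_3}\otimes\cdots\otimes L^{t_l}_{r_l,r_1}
$$
into a simple self-dual vertex operator algebra of CFT type, with $c=13l-6\sum n_i$. For $l=1$ it is the parabolic algebra with $4k=n-2$.

\begin{theorem}\label{main1}
For every $\n$, the vertex operator algebra $\V(\n)$ is $C_2$--cofinite and rational.
\end{theorem}

Its modules are governed by two incommensurable lattices. For $\eps=\pm1$ and $a\in\Q^l$ put $a_{l+1}=\eps a_1$ and
$$
P^\eps_i(a)=\sqrt{t_i}\,a_i-\frac{a_{i+1}}{\sqrt{t_i}},\qquad
Q_\eps(a)=\sum_{i=1}^lP_i^\eps(a)^2=\sum_{i=1}^l(n_ia_i^2-2a_ia_{i+1}).
$$
The bilinear form with $(a,a)_\eps=2Q_\eps(a)$ makes $\Z^l$ a positive definite even lattice. Its discriminant group $D_\eps\subset\Q^l/\Z^l$ has order $2^l(N-2\eps)$, where $N=\prod t_i+\prod t_i^{-1}\ge3$ is an integer. Both groups have $2$--torsion subgroup $H=\frac12\Z^l/\Z^l$. We put $d_\eps=|D_\eps|^{-1/2}$ and $\rho=(\frac12,\dots,\frac12)$. Characters have one variable $q_i=e^{2\pi\mathrm i\tau_i}$ for each Virasoro factor, and we set
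$$
[P]=\prod_{i=1}^l\frac{q_i^{P_i^2}}{\eta(\tau_i)},\qquad
\Theta_{\eps,\lambda}=\sum_{a\in\lambda}[P^\eps(a)]\quad(\lambda\in D_\eps).
$$

\begin{theorem}\label{main2}
\leavevmode
\begin{itemize}
\item[(1)] $\V(\n)$ has exactly $2^l(N+1)$ irreducible modules. They are $J(\lambda)$ and $T(\lambda)$ for $\lambda\in H$, and $R_\eps(\lambda)=R_\eps(-\lambda)$ for $\lambda\in D_\eps\setminus H$. Here $J(\rho)=\V(\n)$, and
$$
\ch J(\lambda)=\tfrac12(\Theta_{+,\lambda}-\Theta_{-,\lambda}),\quad
\ch T(\lambda)=\tfrac12(\Theta_{+,\lambda}+\Theta_{-,\lambda}),\quad
\ch R_\eps(\lambda)=\Theta_{\eps,\lambda}.
$$
\item[(2)] These characters are linearly independent, and the $S$--matrix is determined by
\begin{equation}\label{weil}
S\,\Theta_{\eps,\lambda}=d_\eps\sum_{\mu\in D_\eps}e^{-2\pi\mathrm i(\lambda,\mu)_\eps}\,\Theta_{\eps,\mu}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{corollary}\label{main3}
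Let $\nu\ge3$ be odd and let $\n=(\nu+2,2,\dots,2)$ have length $\nu$. Then $\V(\n)$ has central charge $-5\nu$, and its module category is the Deligne product of a pointed modular category and a modular category of rank $\nu^2+3$. The modular data of the latter are Galois conjugate to the Haagerup--Izumi data of \cite{EG} for the groups $\Z_\nu\times\Z_\nu$ and $\Z_{\nu^2+4}$.
\end{corollary}

For $\nu=3$ this is a Galois conjugate of the modular data of the Haagerup double. The algebras $\V(\n)$ are not unitary, and we identify only their modular data, not the categories themselves.

The construction is given in Section \ref{sec-constr} and $C_2$--cofiniteness is proved in Section \ref{sec-c2}. Rationality takes up Sections \ref{sec-zhu} and \ref{sec-rat}. There we combine monodromy arguments with two theorems of McRae, one of them from the recent preprint \cite{Mc2}. Theorem \ref{main2} and Corollary \ref{main3} are proved in the last two sections.

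\section{The vertex algebras $\V(\n)$}\label{sec-constr}

Throughout, $\N=\Z_{\ge0}$. A module is a sum of finite-dimensional generalized $L(0)$--eigenspaces, with weights bounded below.

\subsection{Virasoro modules}
Let $t>0$ be irrational. We write lowest weights in terms of a \emph{momentum} $P$, which is defined up to sign:
$$
h(P)=P^2-\frac{(t-1)^2}{4t},\qquad P_{r,s}=\frac12\Big(r\sqrt t-\frac s{\sqrt t}\Big).
$$
For $r,s\ge1$ the module $L^t_{r,s}\cong L^{1/t}_{s,r}$ has momentum $P_{r,s}$. We use the following facts.
\begin{itemize}
\item[(V1)] \cite{FF} For $r,s\ge1$ the Verma module of momentum $P_{r,s}$ has two composition factors, of momenta $P_{r,s}$ and $P_{r,-s}$, and these form a block. All other Verma modules are irreducible, and all other blocks have one irreducible object.
\item[(V2)] \cite{FF} The matrix coefficient of a field of type $L^t_{r,1}$ between singular vectors of momenta $P$ and $P'$ is annihilated by
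$$\prod_{k=1-r,\,3-r,\,\dots,\,r-1}\big(P'^2-(P+k\sqrt t/2)^2\big),$$
and this is the only constraint on it. This is a polynomial in the two operators $L(0)$, and the statement holds also when they are not semisimple.
\item[(V3)] \cite{CJORY} The $C_1$--cofinite modules form a rigid semisimple braided tensor category with simple objects $L^t_{r,s}\cong L^t_{r,1}\boxtimes L^t_{1,s}$. Each of the labels $r,s$ obeys the $sl_2$ fusion rules.
\end{itemize}

Let $U=\bigotimes_iL^{t_i}_{1,1}$, with Virasoro vectors $\omega_i$ and modes $L^{(i)}(m)$. We call the $i$--th tensor factor the $i$--th \emph{slot}. Let $\cC$ be the Deligne product of the categories (V3) for the $l$ slots, and $\Ind\cC$ its direct sum completion. Extensions of $U$ in $\Ind\cC$ correspond to commutative algebras with trivial twist, and their modules in $\Ind\cC$ correspond to local modules \cite{CMY}. The image of an intertwining operator with both arguments in $\Ind\cC$ again lies in $\Ind\cC$ \cite{Mi2}, \cite{CMY}.

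For $a\in(\frac12\Z_{>0})^l$ let
$$L_a=\bigotimes_iL^{t_i}_{2a_i,2a_{i+1}},$$
and let $\Phi_a$ be its lowest weight vector. This vector has momentum $P^+(a)$ and weight $Q(a)-Q(\rho)$, where $Q=Q_+$. More generally, a $U$--singular vector of momentum $P\in\C^l$ has weight
\begin{equation}\label{weight}
\textstyle\sum_iP_i^2-Q(\rho),\qquad Q(\rho)=\frac14\sum_i(n_i-2).
\end{equation}
The \emph{$i$--th node} of a simple object of $\cC$ is the pair $(s,r)$ formed by the second label of slot $i-1$ and the first label of slot $i$. When $i$ is fixed we always write
$$t=t_i,\qquad t'=1/t_{i-1},\qquad\mbox{so that}\quad t+t'=n_i\in\Z.$$

\subsection{The construction}
The maps $x\mapsto n_i-1/x$ preserve $[1,\infty)$ and are bounded there, so their composite has a fixed point. This solves (\ref{cycle}), and all $t_i>1$ because some $n_i>2$. If the $t_i$ were rational, the denominator of $t_i$ would be the numerator of $t_{i-1}$, and the denominators would increase strictly around the cycle. Hence the $t_i$ are irrational.

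\begin{proposition}\label{constr}
There is a simple vertex operator algebra $\V(\n)\supset U$ of CFT type, with modules $J(\lambda)$, $\lambda\in H$, such that $J(\rho)=\V(\n)$ and
\begin{equation}\label{dec}
J(\lambda)\cong\bigoplus_{a\in\lambda,\ a_1,\dots,a_l>0}L_a .
\end{equation}
\end{proposition}

\begin{proof}
A rigid semisimple braided category with $sl_2$ fusion rules and simple objects $X_1,X_2,\dots$ is a Temperley--Lieb category $TL(A)$. Here $A$ is the eigenvalue of the braiding on $X_3\subset X_2\otimes X_2$ \cite{FK}. Fix $i$. The modules $L^{t_i}_{r,1}$ generate $TL(A)$ and the modules $L^{t_{i-1}}_{1,s}$ generate $TL(B)$, where the conformal weights give $A^2=e^{\pi\mathrm it}$ and $B^2=e^{\pi\mathrm it'}$. Thus $(AB)^4=1$. Let $g$ generate the pointed braided category of order two with self-braiding $AB$. Then $TL(B)$ is the subcategory of $TL(A)^{\rm rev}\boxtimes\langle g\rangle$ generated by $X_2\boxtimes g$.

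The canonical algebra $\bigoplus_rX_r\boxtimes X_r$ in the completion of $TL(A)^{\rm rev}\boxtimes TL(A)$ is commutative, and the unit component of its multiplication is a non-degenerate pairing \cite{CKM}. Its part with $r$ odd is therefore a commutative algebra $K_i$ in the completion of $TL(B)\boxtimes TL(A)$. Its part with $r$ even, tensored with $g$, is a local $K_i$--module $K_i'$.

Within one slot, the monodromy of $L_{r,1}$ and $L_{1,s}$ is $(-1)^{(r-1)(s-1)}$. So $K_i$ remains commutative and $K_i'$ remains local in $\Ind\cC$, also for $l=1$. For the same reason $K_i$ has trivial monodromy with $K_j$ and $K_j'$ when $j\ne i$. We let $\V(\n)$ be the tensor product of the $K_i$, and obtain the $J(\lambda)$ by replacing some of the $K_i$ by $K_i'$.

For $j\in\N^l$ the weight of $\Phi_{\rho+j}$ is
$$\textstyle\sum_i(n_i-2)j_i(j_i+1)+\sum_i(j_i-j_{i+1})^2 .$$
This is a positive integer for $j\ne0$, and it tends to infinity with $j$. So $\V(\n)$ is a vertex operator algebra of CFT type. By non-degeneracy of the pairing, every non-zero ideal contains $U$.
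\end{proof}

Our arguments need slots $i-1$ and $i$ to be different. We therefore work with the following hypothesis, which $\V(\n)$ satisfies when $l\ge2$.
\begin{itemize}
\item[(H)] $l\ge2$; the $t_i$ are positive and irrational, they satisfy (\ref{cycle}) with $n_i\in\Z$, and $\prod t_i>1$. The vertex operator algebra $V\supset U$ is simple and $\N$--graded, and it has modules $J(\lambda)$ as in (\ref{dec}) with $J(\rho)=V$.
\end{itemize}
Such a $V$ is self-dual, since the projection onto $U$ gives a non-zero invariant form. The decomposition is multiplicity free, so this form is non-degenerate on each $L_a$.

Let $\mathcal L_0$ and $\mathcal L_1$ be the level one integrable $\widehat{sl}_2$--modules, $\mathcal L_0$ being the vacuum.

\begin{lemma}\label{urod}
For $n\ge3$, the vertex algebra $\V(n)\otimes\mathcal L_0$ satisfies {\rm (H)} with $(n_1,n_2)=(n+2,1)$, for a suitable conformal vector of $\mathcal L_0$. With this conformal vector $\mathcal L_1$ has lowest weight $-\frac14$.
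\end{lemma}

\begin{proof}
Let $t+t^{-1}=n$ with $t>1$, and put $t_1=t+1$, $t_2=t/(t+1)$. Give $\mathcal L_0$ the Urod conformal vector. By \cite{BFL} and \cite{ACF}, the algebra $L^t_{1,1}\otimes\mathcal L_0$ is a conformal extension of $L^{t_1}_{1,1}\otimes L^{t_2}_{1,1}$, and
$$
L^t_{r,s}\otimes\mathcal L_\delta\cong\bigoplus_{k\ge1,\ k\equiv r+s+\delta+1\ (2)}L^{t_1}_{r,k}\otimes L^{t_2}_{k,s}.
$$
The lowest weight of the $k$--th summand exceeds that of $L^t_{r,s}$ by $\frac14((r+s-k)^2-1)$. So the four modules $J(\lambda)\otimes\mathcal L_\delta$ have the required form, and $t_1t_2=t>1$.
\end{proof}

Until the proof of Theorem \ref{main1} we assume (H). Let $e_i$ denote the standard basis of $\Z^l$.

\begin{lemma}\label{nonvan}
Let $M\in\Ind\cC$ be a $V$--module and $Y\subset M$ a simple $U$--submodule with $i$--th node $(s,r)$. Suppose that $X_{r'}$ occurs in $X_3\otimes X_r$. Then the action of $L_{\rho+e_i}$ on $Y$ has a non-zero component with $i$--th node $(s',r')$ for some $s'$, the other nodes being unchanged.

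In particular, in $J(\lambda)$ all components $L_{\rho+e_i}\times L_a\to L_{a+ke_i}$, $k=0,\pm1$, allowed by the fusion rules are non-zero.
\end{lemma}

\begin{proof}
Write $L_{\rho+e_i}=X'\boxtimes X$, where $X$ is $L_{3,1}$ in slot $i$ and $X'$ is $L_{1,3}$ in slot $i-1$. By duality, the inclusion $X'\boxtimes X\to V$ gives $V$--linear morphisms
$$\alpha:V\boxtimes X\to V\boxtimes X',\qquad\beta:V\boxtimes X'\to V\boxtimes X$$
in $\Ind\cC$. Since $\End_V(V\boxtimes X)=\Hom_U(X,V\boxtimes X)=\C$, the composite $\beta\alpha$ is a scalar. By the zigzag identities, it is a non-zero multiple of the coefficient of $L_{\rho+e_i}\times L_{\rho+e_i}\to U$. So it is non-zero.

Tensoring with $M$ over $V$, we get an injection $M\boxtimes X\to M\boxtimes X'$. It sends the summand of $Y\boxtimes X$ with node $(s,r')$ into $(L_{\rho+e_i}\cdot Y)\boxtimes X'$. Tensoring with $X'$ does not change the label $r'$, and the claim follows.
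\end{proof}

\section{$C_2$--cofiniteness of the vertex algebra $\V(\n)$}\label{sec-c2}

Let $\mathcal P(V)=V/C_2(V)$. We follow the two steps of \cite{ALM} described in the introduction.

\begin{lemma}\label{finite}
$\mathcal P(V)$ is a finitely generated module over $\C[\overline\omega_1,\dots,\overline\omega_l]$.
\end{lemma}

\begin{proof}
The image of each $L_a$ is finitely generated, because $L_a$ is $C_1$--cofinite. Let $j\in\N^l$, and suppose that $j_i\ge1$ and $m=(e_i,j-e_i)_+>0$ for some $i$. By Lemma \ref{nonvan} and a comparison of weights,
$$
(\Phi_{\rho+e_i})_{-m-1}\Phi_{\rho+j-e_i}\in\C^\times\Phi_{\rho+j}+L_{\rho+j-e_i}+L_{\rho+j-2e_i},
$$
where the last summand is absent if $j_i=1$. The left side lies in $C_2(V)$, which is stable under the negative Virasoro modes. So the image of $L_{\rho+j}$ is contained in the images of summands with smaller index. The remaining $j$ satisfy $(j,j)_+\le\sum_ij_i(e_i,e_i)_+$, and there are only finitely many of them.
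\end{proof}

\begin{remark}
{\em The proofs of Lemmas \ref{nonvan} and \ref{finite} also apply for $l=1$. They show that $\V(n)$ is strongly generated by $\omega$ and one primary vector of weight $2n-4$.}
\end{remark}

\begin{theorem}\label{c2}
$V$ is $C_2$--cofinite.
\end{theorem}

\begin{proof}
Let $\varphi:\mathcal P(V)\to\C$ be an algebra homomorphism, regarded as a functional on $V$, and put $\mu_i=\varphi(\omega_i)$. By Lemma \ref{finite} it suffices to show that all $\mu_i$ vanish.

The derivation $\{\overline\omega_i,\cdot\}$ kills every $\overline\omega_j$. It preserves each minimal prime of $\mathcal P(V)$, and it vanishes on the quotient, which is algebraic over the $\overline\omega_j$. Hence for all $v\in V$,
\begin{equation}\label{ward}
\varphi(L^{(i)}(-m)v)=\delta_{m,2}\,\mu_i\,\varphi(v)\qquad(m\ge1).
\end{equation}
So the restriction of $\varphi$ to $L_a$ is determined by $\varphi(\Phi_a)$, and it is a product of functionals on the slots.

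Fix $i$, and put $\Phi=\Phi_{\rho+e_i}$ and $h=2t-1$. The product $Y(\Phi,z)\Phi$ has components in $L_{\rho+ke_i}$, $k=0,1,2$, and each is a product of Virasoro intertwining operators. Thus for $b=0,1,2$,
\begin{equation}\label{twopoint}
F_b(z):=\varphi\big(Y(L^{(i-1)}(-1)^b\Phi,z)\Phi\big)=\sum_{k=0}^2f_k(z)\,g_k^{(b)}(z),
\end{equation}
where $f_k$ comes from slot $i$ and $g_k$ from slot $i-1$.

In slot $i$ the vector $\Phi$ is killed by $L(-1)^3-4tL(-2)L(-1)+2thL(-3)$. By (\ref{ward}), the modes $L(-2)$ and $L(-3)$ act on the two-point function as $\mu_i+hz^{-2}-z^{-1}\partial_z$ and $-2hz^{-3}+z^{-2}\partial_z$. With $\theta=z\partial_z$ we obtain
\begin{equation}\label{ode}
(\theta+2h)(\theta+h)(\theta-2t)f_k=4t\mu_iz^2\,\theta f_k .
\end{equation}
The exponents $-2h,-h,2t$ correspond to $k=0,1,2$. The $g_k$ satisfy the same equation with $t',\mu_{i-1}$ in place of $t,\mu_i$. Moving constants into the $f_k$, we may assume that $g_0,g_1,g_2$ is a basis of solutions. We have $f_0\ne0$, since $\varphi(\mathbf 1)=1$ and the vacuum occurs in $Y(\Phi,z)\Phi$.

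By (\ref{ode}), $f_0=z^{-2h}\sum_mc_mz^{2m}$ with
$$
\frac{c_{m+1}}{c_m}=\frac{4t\mu_i\,(2m-2h)}{(2m+2)(2m+2-h)(2m+2-2h-2t)} .
$$
As $t$ is irrational, none of the linear factors vanishes, and the ratio is $t\mu_im^{-2}(1+o(1))$. So the entire function $z^{2h}f_0$ has exponential type exactly $2|t\mu_i|^{1/2}$.

On the other hand, $\varphi$ kills $C_2(V)$, so each $F_b$ is a polynomial in $z^{-1}$. The inverse of the Wronskian matrix $(g_k^{(b)})$ solves a first order linear system. As $z\to\infty$ its coefficient matrix tends to a matrix with eigenvalues $0,\pm2(t'\mu_{i-1})^{1/2}$. By Gronwall's inequality, this inverse has exponential type at most $2|t'\mu_{i-1}|^{1/2}$ in $|\arg z|\le\pi$. Solving (\ref{twopoint}) for $f_0$, we find
$$t_i\,|\mu_i|\le t_{i-1}^{-1}\,|\mu_{i-1}|\qquad\mbox{for all }i.$$
If one $\mu_i$ were non-zero, all would be, and the product of these inequalities would give $\prod t_i\le1$. So all $\mu_i=0$.
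\end{proof}

\section{Zhu's algebra and the minimal conformal weight}\label{sec-zhu}

Let $M$ be a $V$--module. A \emph{top level} $M(0)$ is a non-zero generalized $L(0)$--eigenspace such that no weight of $M$ is smaller by a positive integer. Zhu's algebra $A(V)$ acts on it by the zero modes $o(v)$, and its vectors are killed by all $L^{(j)}(m)$ with $m>0$.

Fix $i$, put $\Phi=\Phi_{\rho+e_i}$ and $h=2t-1$, and let $a\in\rho+\N^l$ satisfy $r=2a_i\ge3$. Put $s=2a_{i+1}$ and
$$Z_k=o(\Phi_{a+ke_i})\in\End M(0),\qquad k=0,\pm1 .$$
Let $E\subset\End M(0)$ be the bimodule over the operators $L^{(j)}(0)$ generated by the $Z_k$. It contains the zero modes of all vectors in the $L_{a+ke_i}$. We say that a functional $\xi$ on $E$ has \emph{momentum $P$} if, for every $j$, left and right multiplication by $L^{(j)}(0)$ both act on $\xi$ by $h(P_j)$.

For such $\xi$ the Virasoro Ward identities give
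\begin{equation}\label{four}
\xi\Big(o\big(Y(L^{(i)}(-1)^bL^{(i-1)}(-1)^{b'}\Phi,z-1)\Phi_a\big)\Big)=\sum_{k=-1}^1C_k\,\xi(Z_k)\,f_k^{(b)}(z)\,g_k^{(b')}(z).
\end{equation}
Here $C_k\ne0$ by Lemma \ref{nonvan}, and the $f_k$ are the conformal blocks of slot $i$. They form a basis of the solution space $\cF$ of a third order Fuchsian equation, which comes from the null vector used in (\ref{ode}). By (V2) its exponents are as follows, with $x=2\sqrt t\,P_i$:
\begin{equation}\label{exp}
\begin{array}{ll}
z=0: & -h,\quad -h+t\pm x,\\[2pt]
z=\infty: & h,\quad h+t\pm x,\\[2pt]
z=1: & \beta_{-1}=1+s-(r+1)t,\quad\beta_0=1-2t,\quad\beta_1=1-s+(r-1)t .
\end{array}
\end{equation}
The block $f_k$ has exponent $\beta_k$ at $z=1$. The $g_k$ form a basis of the analogous space $\cG$, with $t'$ and $y=2\sqrt{t'}P_{i-1}$ in place of $t$ and $x$.

\begin{lemma}\label{inv}
The tensor $\sum_kC_k\xi(Z_k)f_k\otimes g_k$ is invariant under monodromy. Hence
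$$\cF_\xi={\rm span}\{f_k\mid\xi(Z_k)\ne0\}$$
is a subrepresentation of $\cF$, and it is dual to a subrepresentation of $\cG$.
\end{lemma}

\begin{proof}
The left side of (\ref{four}) is the expansion at $z=1$ of a matrix coefficient of a product of two vertex operators. So it is a rational function. These functions, for $0\le b,b'\le2$, determine the tensor.
\end{proof}

We shall use the \emph{Fuchs relation} in two forms. If a one-dimensional subquotient of the monodromy representation has exponents $\alpha,\beta,\gamma$ at $0,1,\infty$, then $\alpha+\beta+\gamma\in\Z$. If a solution with leading exponents $\alpha,\beta,\gamma$ spans an invariant line, then $\alpha+\beta+\gamma\in\Z_{\le0}$. Indeed, that solution is $z^\alpha(z-1)^\beta$ times a polynomial of degree $-\alpha-\beta-\gamma$.

\begin{proposition}\label{real}
Every joint eigenvalue of the $L^{(j)}(0)$ on a top level has real momentum. Consequently, all weights of all $V$--modules are at least $-Q(\rho)$.
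\end{proposition}

\begin{proof}
Let $P$ be such a momentum. Fix $i$ and take $a=\rho+e_i$, so that $Z_{-1}$ is the identity. Then $E$ contains the projection onto the generalized eigenspace of $P$. So $E$ has a non-zero functional $\xi$ of momentum $P$, and $\cF_\xi\ne0$.

Suppose that $|\im x|>|\im y|$. By the duality in Lemma \ref{inv}, no exponent involving $x$ occurs in $\cF_\xi$. Thus $\cF_\xi$ is a line with exponents $-h,\beta_k,h$. This contradicts the Fuchs relation, because $\beta_k$ is irrational. Therefore
$$\sqrt{t_i}\,|\im P_i|\le|\im P_{i-1}|/\sqrt{t_{i-1}}\qquad\mbox{for all }i,$$
and $\prod t_i>1$ forces $\im P=0$. The last assertion follows from (\ref{weight}).
\end{proof}

\begin{proposition}\label{scalar}
If $M(0)$ has weight $-Q(\rho)$, then $A(V)$ acts on $M(0)$ by scalars. In particular, there is at most one irreducible $V$--module of lowest weight $-Q(\rho)$.
\end{proposition}

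\begin{proof}
By Proposition \ref{real} the only momentum on $M(0)$ is $P=0$. So the operators $p_j=L^{(j)}(0)-h(0)$, which play the role of $P_j^2$, are nilpotent. We first show that they vanish.

Fix $i$ and take $a=\rho+e_i$. In the polynomial (V2) for odd $r$, only the factor $P'^2-P^2$ vanishes at $P=P'=0$. Hence the $p_j$ commute with the $Z_k$, and $E$ is a module over the local ring $\mathcal O=\C[[p_1,\dots,p_l]]$. Formula (\ref{four}) now holds without $\xi$, with $\cF$ and $\cG$ free of rank three over $\mathcal O$ and with $x^2=4tp_i$, $y^2=4t'p_{i-1}$. So the tensor
$$Z=\textstyle\sum_kC_kZ_k\otimes f_k\otimes g_k\in E\otimes_{\mathcal O}\cF\otimes_{\mathcal O}\cG$$
is invariant under monodromy.

The monodromy at $0$ splits $\cF$ as $\cF^0\oplus\cF^1$. Here $\cF^0$ belongs to the exponent $-h$ and $\cF^1$ to the other two. On $\cF^1$ the monodromy is $e^{2\pi\mathrm i(t-h)}m$, where $m+m^{-1}=2\cos2\pi x$. Define $\cG^0$, $\cG^1$ and $m'$ in the same way. Since $t$ is irrational and $t+t'\in\Z$, the mixed components of $Z$ vanish, and the component $Z^{11}$ is fixed by $m\otimes m'$. So $Z^{11}$ is killed by
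$$\Delta=\cos2\pi x-\cos2\pi y\in\mathcal O.$$

Suppose that $\Delta E\ne0$. Apply to $\Delta Z$ a non-zero functional on $\Delta E$ which vanishes on all $p_j\Delta E$. We get a non-zero invariant tensor at $P=0$ which lies in $\cF^0\otimes\cG^0$. Then $\cF^0$ is an invariant line. Modulo $\Z$, the sum of its exponents lies in $\{0,t\}+\{-4t,-2t,2t\}$, which contradicts the Fuchs relation. So $\Delta=0$ on $M(0)$.

Now $\Delta$ is a unit times $x^2-y^2$. Hence $t_ip_i=p_{i-1}/t_{i-1}$ on $M(0)$ for all $i$. Going around the cycle gives $p_i=0$.

It remains to show that every $o(\Phi_a)$ is a scalar. If not, there is a functional $\xi$ on $\End M(0)$ which kills the identity but not all $o(\Phi_a)$. It has momentum $0$. Choose $a$ with $\xi(o(\Phi_a))\ne0$ and $\sum a_j$ minimal. Then $a\ne\rho$, so there is an $i$ with $r=2a_i\ge3$. We have $\xi(Z_{-1})=0$ and $\xi(Z_0)\ne0$, which leaves two cases.

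If $\cF_\xi=\C f_0+\C f_1$, then the exponents of $\cF/\cF_\xi$ have sum in $\{0,t,2t\}-(r+1)t+\Z$. This is impossible. If $\cF_\xi=\C f_0$, then the leading exponents of $f_0$ have sum $1-2t$, $1-t$ or $1$. None of these lies in $\Z_{\le0}$.

The last assertion follows by applying the first to a direct sum of two modules.
\end{proof}

\section{Rationality of the vertex algebra $\V(\n)$}\label{sec-rat}

By Theorem \ref{c2}, $V$ is $\N$--graded, simple, self-dual and $C_2$--cofinite. We use the following results on such algebras.
\begin{itemize}
\item[(C1)] The $V$--modules form a finite abelian braided tensor category \cite{Hu2}, and all conformal weights are rational \cite{Mi1}. If this category is semisimple, then $V$ is rational (see \cite{Mc1}).
\item[(C2)] This category is rigid \cite[Corollary 1.2]{Mc2}.
\item[(C3)] Being rigid, it is a factorizable ribbon category \cite{Mc1}, and hence unimodular \cite{ENO}. So projective modules are injective, and the projective cover of an irreducible module $M$ has socle $M$.
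\end{itemize}
From now on $\boxtimes$ is the tensor product of $V$--modules.

\begin{lemma}\label{proj}
An irreducible module $M$ of lowest weight $-Q(\rho)$ is projective.
\end{lemma}

\begin{proof}
The projective cover of $M$ is generated by a vector $v$ of generalized weight $-Q(\rho)$. By Proposition \ref{real} this weight space is a top level, so it equals $A(V)v$. By Proposition \ref{scalar} it is one-dimensional. Thus $M$ occurs only once in its projective cover. By (C3) it is both the top and the socle.
\end{proof}

\begin{lemma}\label{current}
Each $J=J(\lambda)$ is irreducible and self-dual, and $J\boxtimes J\cong V$.
\end{lemma}

\begin{proof}
Irreducibility follows from Lemma \ref{nonvan}. Let $M\in\Ind\cC$ be a non-zero $V$--module all of whose labels are odd. Applying Lemma \ref{nonvan} repeatedly, we find a summand of $M$ whose nodes are $(s_i,1)$. By the same lemma, its $i$--th node can be changed to some $(s',3)$. The weight then changes by $2t+\frac14(s'^2-s_i^2)t'$ modulo $\Q$. So $s'^2-s_i^2=8$, which gives $s_i=1$.

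Thus $M$ contains $U$, and therefore $V$. Since $M$ is semisimple over $U$, vacuum-like vectors lift from quotients of $M$. By induction on the length, $M$ is a direct sum of copies of $V$.

This applies to $J\boxtimes J$, which is non-zero by (C2). Finally, $\Hom(J\boxtimes J,V)\cong\Hom(J,J')$ has dimension at most one.
\end{proof}

Put $J_i=J(\rho+\frac12e_i)$. The next lemma says that tensoring with $J_i$ lowers a momentum, except at the degenerate values $P_{1,s}$. Its proof is given at the end of the section.

\begin{lemma}\label{shift}
Let $M$ be an irreducible $V$--module containing a $U$--singular vector of momentum $P$, and put $x=2\sqrt t\,P_i$. Assume that
$$x\notin\Z,\qquad x+t\notin\Z,\qquad t-x\notin\Z_{>0}.$$
Then $J_i\boxtimes M$ has a $U$--composition factor with momentum $P_i-\frac12\sqrt t$ in slot $i$, one of $P_{i-1}\pm\frac12\sqrt{t'}$ in slot $i-1$, and $P_j$ in every other slot $j$.
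\end{lemma}

\begin{theorem}\label{rat}
Every $V$--module is completely reducible.
\end{theorem}

\begin{proof}
By rigidity it suffices to prove that $V$ is projective. Suppose that
$$0\to B\to\widetilde B\to V\to0$$
does not split, with $B$ irreducible. If all composition factors of $\widetilde B$ in the $U$--block of the vacuum were isomorphic to $U$, then $\mathbf 1$ would lift to a vector killed by every $L^{(j)}(-1)$. That would split the sequence. So $B$ has a composition factor in this block other than $U$, and in particular $B\notin\Ind\cC$.

Let $\mathcal B$ be the orbit of $B$ under tensoring with the $J_i$. No member of $\mathcal B$ lies in $\Ind\cC$. Hence no member has a $U$--submodule isomorphic to $U$.

For $r\in\N^l$ let $\mathfrak b(r)$ be the $U$--block with momenta $P_{r_i,\pm r_{i+1}}$. The module $B$ meets $\mathfrak b(1,\dots,1)$. Choose $M\in\mathcal B$ meeting $\mathfrak b(r)$ with $\sum r_i$ minimal. The corresponding block component has a simple $U$--submodule, say with momenta $P_{r_i,\sigma_ir_{i+1}}$, where $\sigma_i=\pm1$.

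Suppose that $r\ne0$. In slot $i$ we have $x=r_it-\sigma_ir_{i+1}$. So Lemma \ref{shift} applies if $r_i\ge2$, and also if $r_i=1$ and $\sigma_ir_{i+1}\le0$. If neither happens for any $i$, then going around the cycle shows that all $r_i=1$ and all $\sigma_i=1$. The submodule is then $U$, which we have excluded.

So for some $i$ the module $J_i\boxtimes M$ has a composition factor in which $r_i$ is replaced by $r_i-1$ in slot $i$ and by $r_i\pm1$ in slot $i-1$. With the plus sign, its weight would be $r_it'$ modulo $\Q$, contrary to (C1). Hence $J_i\boxtimes M$ meets $\mathfrak b(r-e_i)$, which contradicts minimality.

Thus $r=0$, and $M$ has lowest weight $-Q(\rho)$. By Lemmas \ref{proj} and \ref{current}, $B$ is projective. By (C3) it is injective, so the sequence splits after all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $l\ge2$ we apply Theorems \ref{c2} and \ref{rat}. For $l=1$ we apply them to $W=\V(n)\otimes\mathcal L_0$, using Lemma \ref{urod}. Since $\mathcal P(W)=\mathcal P(\V(n))\otimes\mathcal P(\mathcal L_0)$, the algebra $\V(n)$ is $C_2$--cofinite. If $M$ is a $\V(n)$--module, then the $W$--module $M\otimes\mathcal L_0$ is completely reducible, and hence so is $M$.
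\end{proof}

\begin{corollary}\label{min}
For every $\n$, all weights of $\V(\n)$--modules are at least $-Q(\rho)$, and at most one irreducible module attains this value.
\end{corollary}

\begin{proof}
For $l\ge2$ this is contained in Propositions \ref{real} and \ref{scalar}. For $l=1$ apply them to the $W$--modules $M\otimes\mathcal L_1$. The bound for $W$ is $-\frac14(n-2)-\frac14$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{shift}]
Let $v$ be the singular vector. Put $L=L_{\rho+e_i/2}$, $\Psi=\Phi_{\rho+e_i/2}$ and $\widetilde M=J_i\boxtimes M$. By Lemma \ref{current} there are intertwining operators
$$\mathcal Y_2:J_i\times M\to\widetilde M,\qquad\mathcal Y_1:J_i\times\widetilde M\to M,\qquad0\ne\mathcal Y:J_i\times J_i\to V$$
with $\mathcal Y_1(u_1,z_1)\mathcal Y_2(u_2,z_2)=Y_M(\mathcal Y(u_1,z_1-z_2)u_2,z_2)$. All these modules are irreducible. So the matrix coefficients of $\mathcal Y_1(\cdot,1)\mathcal Y_2(\cdot,z)$ have a common scalar monodromy around $0$, and likewise around $1$.

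Let $N_1\subset\widetilde M$ be spanned by the coefficients of $\mathcal Y_2(L,z)Uv$, where $Uv$ is the $U$--module generated by $v$. Let $N_2\subset M$ be spanned by those of $\mathcal Y_1(L,z)N_1$. The coefficients of $\mathcal Y(L,z)L$ span a submodule of $U\oplus L_{\rho+e_i}$, which contains $U$ since $J_i$ is self-dual. By associativity, $N_2$ is obtained by letting this submodule act on $Uv$. In particular $v\in N_2$.

Decompose $N_2$ according to the classes modulo $\Z$ of the eigenvalues of $L^{(i)}(0)$. Let $v'$ be a singular vector in the dual of the summand containing $v$. By (V2), its momentum in slot $i$ is $P_i+k\sqrt t$ with $k\in\{0,\pm1\}$, and $k^2t+kx\in\Z$. So either $k=0$, or $k=-1$ and $t-x\in\Z$.

Let $h_2=\frac34t-\frac12$ and $h_2'=\frac34t'-\frac12$ be the weights of $\Psi$ in slots $i$ and $i-1$. Consider
$$
G(z,w)=z^{-h_2-h(P_i)}w^{-h_2'-h(P_{i-1})}\big\langle v',\mathcal Y_1(\Psi,1)\,z^{L^{(i)}(0)}w^{L^{(i-1)}(0)}\,\mathcal Y_2(\Psi,1)v\big\rangle .
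$$
Its derivatives at $w=z$ are the matrix coefficients of
$$\mathcal Y_1(\Psi,1)\,\mathcal Y_2\big(L^{(i)}(-1)^bL^{(i-1)}(-1)^{b'}\Psi,z\big).$$
By the Ward identities they determine $v'$ on $N_2$, so $G\ne0$. The null vector of level two gives a second order Fuchsian equation for $G$ in the variable $z$, with exponents
$$
\begin{array}{ll}
z=0: & -h_2+\frac t4\pm\frac x2,\\[2pt]
z=\infty: & h_2+\frac t4\pm(\frac x2+kt),\\[2pt]
z=1: & 1-\frac32t,\quad\frac t2 .
\end{array}
$$

By (V2), every simple quotient of $N_1$ has momenta $P_i\pm\frac12\sqrt t$ and $P_{i-1}\pm\frac12\sqrt{t'}$ in slots $i$ and $i-1$, and $P_j$ in the others. Assume that the lemma fails. Then all eigenvalues of $L^{(i)}(0)$ on $N_1$ lie in $h(P_i+\frac12\sqrt t)+\Z$. Since $x\notin\Z$, it follows that $G=f(z)g(w)$, where $f$ is the solution with exponent $-h_2+\frac t4+\frac x2$ at $0$.

Now $f'/f$ is a quotient of two matrix coefficients with the same monodromy. So it is single-valued, and $f$ spans an invariant line. The sum of the leading exponents of $f$ is one of
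$$1+x+(k-1)t,\qquad1-(k+1)t,\qquad x+(k+1)t,\qquad(1-k)t .$$
For $k=0$, our assumptions show that none of these lies in $\Z_{\le0}$. For $k=-1$ we have $x\in t+\Z$, so the second equals $1$ and the others are irrational. This contradicts the Fuchs relation.
\end{proof}

\section{Irreducible characters and classification of irreducible modules}\label{sec-class}

Let $V=\V(\n)$ with $l\ge1$, and let $(S_{M,M'})$ be its $S$--matrix \cite{Z}. By \cite{Hu1} this matrix is symmetric, its square is charge conjugation, and the Verlinde formula holds. In particular, $S_{J,M}\ne0$ for every simple current $J$. We also use Galois symmetry \cite{CG}: each $\sigma\in{\rm Gal}(\overline\Q/\Q)$ permutes the irreducible modules in such a way that
$$\sigma(S_{M,M'})=\pm S_{\sigma M,M'},$$
with a sign independent of $M'$. Lemma \ref{current} holds for $l=1$ with the same proof.

By (V1), the character $\ch M$ is a formal sum of Verma characters $[P]$ with integer coefficients. If $a\in\Q^l$ has no zero coordinate, then $[P^\eps(a)]$ determines $\eps$ and $\pm a$, because the $t_i$ are irrational. So the $\Theta_{\eps,\lambda}$ with $\lambda\in D_\eps/\pm$ are linearly independent. From (\ref{dec}) and (V1) we get
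$$\ch J(\lambda)=\tfrac12(\Theta_{+,\lambda}-\Theta_{-,\lambda}),$$
where the terms having a zero coordinate cancel on the right.

The next lemma is a case of the modularity of multivariable traces, cf. \cite{KM}.

\begin{lemma}\label{multi}
Suppose that $\chi=\sum_Mc_M\ch M$ lies in the span of the $\Theta_{\eps,\lambda}$. Then
$$\sum_{M,M'}c_MS_{M,M'}\ch M'=S\chi,$$
where the right side is defined by {\rm(\ref{weil})}.
\end{lemma}

\begin{proof}
Let $u\in U$. By Zhu's recursion, the trace function of $u$ on $M$ is obtained from $\ch M$ by applying modular differential operators in the separate variables $\tau_i$ and then putting all $\tau_i=\tau$. These operators do not depend on $M$, and every monomial in the $\partial_{\tau_i}$ occurs as a leading term. So these trace functions together determine $\ch M$.

By Poisson summation, the substitution $\tau_i\mapsto-1/\tau_i$ in all variables acts on the $\Theta_{\eps,\lambda}$ by (\ref{weil}). The claim now follows from Zhu's theorem, applied to all $u\in U$.
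\end{proof}

\begin{proposition}\label{galois}
For each $\lambda\in H$ there is an irreducible module $T(\lambda)$ with character $\frac12(\Theta_{+,\lambda}+\Theta_{-,\lambda})$. For every irreducible $M$, the number $s_M=S_{T(0),M}$ is positive, and
\begin{equation}\label{growth}
s_M=\lim_{y\to0^+}e^{-\pi l/(12y)}\ch M(\mathrm iy,\dots,\mathrm iy).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{multi},
$$
\sum_MS_{J(\lambda),M}\ch M=\tfrac12\sum_\eps\eps\,d_\eps\sum_{\mu\in D_\eps}e^{-2\pi\mathrm i(\lambda,\mu)_\eps}\Theta_{\eps,\mu},
$$
and here the exponentials are $\pm1$. Since $N^2-4$ is not a square, some $\sigma$ changes the sign of $d_+/d_-$. Apply $\sigma$ to all coefficients, and then use Lemma \ref{multi} once more. We find that $T(\lambda)=\sigma J(\lambda)$ has character $\pm\frac12(\Theta_{+,\lambda}+\Theta_{-,\lambda})$, and the sign must be positive.

The character of $T(0)$ contains $[0]$ once. By Corollary \ref{min}, $T(0)$ is the unique irreducible module of minimal weight. Since $c+24Q(\rho)=l$, this gives (\ref{growth}), and so $s_M\ge0$. Finally, $s_M=\pm\sigma(S_{J(0),M})\ne0$.
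\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The limit (\ref{growth}) for $\Theta_{\eps,\mu}$ equals $d_\eps$. Hence
$$s_{J(\lambda)}=\tfrac12(d_+-d_-),\qquad s_{T(\lambda)}=\tfrac12(d_++d_-).$$
Apply Lemma \ref{multi} to $\ch T(0)$ and subtract the contributions of these modules. We obtain
\begin{equation}\label{sum}
{\sum_M}'\,s_M\ch M=\sum_\eps\ \sum_{\mu\in(D_\eps\setminus H)/\pm}d_\eps\,\Theta_{\eps,\mu},
\end{equation}
where the left side runs over the remaining irreducible modules.

Suppose that $b\in\Q^l$ represents an element of $D_\eps\setminus H$, and extend it by $b_{i+l}=\eps b_i$. The conditions $2(n_ib_i-b_{i-1}-b_{i+1})\in\Z$ show that
\begin{equation}\label{generic}
(2b_i,2b_{i+1})\notin\Z^2\qquad\mbox{for all }i .
\end{equation}
So each Verma module on the right of (\ref{sum}) is irreducible and alone in its block. Also, distinct $b$ in one class $\mu$ give distinct $[P^\eps(b)]$. Since $s_M>0$, all composition factors of the modules on the left are among these Verma modules.

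\smallskip
\emph{The case $l\ge2$.} Fix $\eps$ and $\mu\in D_\eps\setminus H$, and take $a\in\mu$ with all $a_i>0$. Let $M$ be a module on the left of (\ref{sum}) which contains $[P^\eps(a)]$. For $\delta\in\Z^l$ let
$$M_\delta=J_1^{\delta_1}\boxtimes\dots\boxtimes J_l^{\delta_l}\boxtimes M,$$
which depends only on $\delta$ modulo $2$. We claim that $M_\delta$ contains $[P^\eps(a+\delta/2)]$.

Suppose this holds for $\delta$, and put $b=a+\delta/2$. By (\ref{generic}), Lemma \ref{shift} applies with both signs of $P_i$. So $M_{\delta\pm e_i}$ contains $[P^\eps(b\pm e_i/2)]$, or else the momentum with the opposite shift in slot $i-1$. The weights of these two candidates differ by $2b_{i-1}-2t'b_i$, up to sign.

If $b_i>0$ this difference is irrational, so (C1) excludes the second candidate. This proves the claim for $\delta\in\N^l$. Now $Q_\eps$ is well defined modulo $\Z$ on $D_\eps$. Hence, for every $\delta$, the weights of $M_\delta$ lie in $Q_\eps(a+\delta/2)-Q(\rho)+\Z$. By (\ref{generic}) the difference above is never an integer. So the second candidate is always excluded, and the claim follows.

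Taking $\delta\in2\Z^l$ gives $\ch M\ge\Theta_{\eps,\mu}$ coefficientwise. Hence $s_M\ge d_\eps$ by (\ref{growth}). The coefficient of $[P^\eps(a)]$ in (\ref{sum}) gives $s_M\le d_\eps$, so $s_M=d_\eps$.

Two different theta series share only terms with a zero coordinate, and these do not contribute to (\ref{growth}). So different pairs $(\eps,\pm\mu)$ give different modules $M$. These modules already account for the whole right side of (\ref{sum}). Therefore $\ch M=\Theta_{\eps,\mu}$, and there are no further irreducible modules.

\smallskip
\emph{The case $l=1$.} The action of $V$ shifts momenta by elements of $\Z\sqrt t+\Z/\sqrt t$. So each $M$ on the left of (\ref{sum}) has character $\sum_{a\in\mu}m(a)[P^\eps(a)]$ for a single pair $(\eps,\pm\mu)$, with $m$ bounded.

Let $\Lambda_\eps=P^\eps(\Z)\subset\mathbb R$, and let $\Lambda_\eps^*$ be its dual for the pairing $2PP'$. To each irreducible module attach an even tempered measure by replacing $[P]$ with $\delta_P+\delta_{-P}$. All these measures are supported on $\Lambda_+^*\cup\Lambda_-^*$. Gaussians span a dense subspace of the even Schwartz functions, so by Zhu's theorem the span of these measures is stable under the Fourier transform.

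The measure of $M$ is supported on $\Lambda_\eps^*$, so its Fourier transform is $\Lambda_\eps$--periodic. The lattices $\Lambda_+$ and $\Lambda_-$ are incommensurable, so this transform is also supported on $\Lambda_\eps^*$. Hence the measure of $M$ is $\Lambda_\eps$--periodic. That is, $\ch M=m_M\Theta_{\eps,\mu}$ for a positive integer $m_M$, and $s_M=m_Md_\eps$. Now (\ref{sum}) gives $\sum m_M^2=1$ for each pair $(\eps,\pm\mu)$.

\smallskip
This proves (1) in both cases. The number of modules is
$$2\cdot2^l+\tfrac12\big(|D_+|+|D_-|-2\cdot2^l\big)=2^l(N+1).$$
Assertion (2) follows from Lemma \ref{multi} and linear independence.
\end{proof}

\subsection{Irreducible $\V(n)$--modules: lowest weights}
For the parabolic algebra $\V(n)$, with $4k=n-2$, the $2n+2$ irreducible modules are listed below.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
module & range & lowest weight\\ \hline
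$J(\frac12)=\V(n)$ & & $0$\\ \hline
$J(0)$ & & $3k$\\ \hline
$T(\frac12)$ & & $0$\\ \hline
$T(0)$ & & $-k$\\ \hline
$R_+(\frac j{2n-4})$ & $1\le j\le n-3$ & $\frac{j^2}{4(n-2)}-k$\\ \hline
$R_-(\frac j{2n+4})$ & $1\le j\le n+1$ & $\frac{j^2}{4(n+2)}-k$\\ \hline
\end{tabular}
\end{center}

\medskip
For $n=3$ these are the eight lowest weights of the tensor product of the Virasoro minimal models $(2,5)$ and $(3,5)$, which has $c=-5$.

\section{The Haagerup--Izumi series}

Assume that $N$ is odd. Then $D_\eps=H\oplus G_\eps$ is an orthogonal sum, with $|G_\eps|=N-2\eps$. The forms $Q_+$ and $Q_-$ agree modulo $\Z$ on $H$ and are non-degenerate there. By Theorem \ref{main2} the $J(\lambda)$ generate a pointed modular subcategory, which is a Deligne factor by \cite{Mu}.

The complementary factor has simple objects
$$J(\rho),\qquad T(\rho),\qquad R_\eps(\rho+g)\quad\big(g\in(G_\eps\setminus0)/\pm\big),$$
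with twists $1$, $1$ and $e^{2\pi\mathrm iQ_\eps(g)}$. Put $a=|G_+|^{-1/2}$ and $b=|G_-|^{-1/2}$. Listing $R_+$ before $R_-$, its $S$--matrix is proportional to
\begin{equation}\label{HI}
\begin{pmatrix}
\frac{a+b}2&\frac{a-b}2&a&-b\\[3pt]
\frac{a-b}2&\frac{a+b}2&a&b\\[3pt]
a&a&2a\cos2\pi(g,g')_+&0\\[3pt]
-b&b&0&2b\cos2\pi(g,g')_-
\end{pmatrix}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{main3}]
We have $c=13\nu-18\nu$. Let $A$ be the product of the matrices $\left(\begin{smallmatrix}n_i&-1\\1&0\end{smallmatrix}\right)$. Eliminating variables by the three-term recursion gives $N=\operatorname{tr}A$ and $G_\eps\cong\Z^2/(A-\eps)\Z^2$. In our case
$$A=\begin{pmatrix}\nu^2+\nu+1&-\nu^2\\ \nu&1-\nu\end{pmatrix}.$$
So $N=\nu^2+2$, $G_+\cong\Z_\nu\times\Z_\nu$ and $G_-\cong\Z_{\nu^2+4}$. The complementary factor has rank $N+1=\nu^2+3$.

The elements of $G_+$ are the vectors $g$ with $g_i=(x+(i-1)y)/\nu$, where $x,y\in\Z$. They satisfy $Q_+(g)\equiv(x^2-y^2)/\nu$ modulo $\Z$. Thus the form on $G_+$ is hyperbolic.

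The untwisted Haagerup--Izumi data of \cite{EG} have the shape (\ref{HI}) with $b$ replaced by $-b$, with the hyperbolic form on $\Z_\nu\times\Z_\nu$ and a non-degenerate form on $\Z_{\nu^2+4}$. Since $\nu$ and $\nu^2+4$ are coprime, a Galois automorphism can fix the first form and carry $Q_-$ to any non-degenerate form on this cyclic group. It preserves the shape (\ref{HI}) up to the sign of $b$. Once the two forms are given, that sign is fixed by the relation $(ST)^3\propto S^2$. The corollary follows.
\end{proof}

\end{document}
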